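\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\tTh}{\widetilde\Theta}

\title{The Gain over Random Assignment at Bounded Degree:\\
Exponent Two-Thirds for Max-$k$SAT and General CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\ge3$, a random assignment gives the best possible approximation ratio
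$1-2^{-k}$ for Max-E$k$SAT unless $\mathsf P=\mathsf{NP}$. If no variable occurs
in more than $d$ clauses, the ratio can be raised by $\Omega(1/d)$
(H{\aa}stad, 2000), and it is hard to raise it by more than $O(1/\sqrt d)$
(Trevisan, 2001). The second bound is known to be attained for parity
constraints of odd arity and for triangle-free instances.

We show that neither exponent is the right one. For every $k\ge4$, the optimal
ratio for Max-E$k$SAT at degree $d$ is
\[
 1-2^{-k}+\tTh(d^{-2/3}),
\]
assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$. The algorithm applies to every
weighted constraint satisfaction problem of fixed arity and alphabet. Whenever
the optimum exceeds the value of a random assignment by a constant, it gains
$\tOm(d^{-2/3})$, with no assumption on how the constraints overlap. Thus $2/3$
is the exact worst-case exponent over all approximation-resistant predicates.
\end{abstract}

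\tableofcontents

\section{Introduction}\label{sec:intro}

A constraint satisfaction problem (CSP) of arity $k$ has variables over a finite
alphabet and a list of weighted constraints. Each constraint assigns a payoff in
$[0,1]$ to the labels of at most $k$ distinct variables. We scale the weights to
sum to one. Let $\val(x)$ be the weighted payoff of an assignment $x$, let
$\opt$ be its maximum, and let $\mu$ be its mean under a uniformly random
assignment. In Max-E$k$SAT, each constraint is a disjunction of literals on
exactly $k$ Boolean variables, so $\mu=1-2^{-k}$. For $k\ge3$ this problem is
\emph{approximation resistant}: every fixed ratio above $\mu$ is NP-hard to
attain~\cite{Has01}.

The \emph{degree} of an instance is the largest number of constraints containing
one variable. Weights are ignored, and repeated constraints count separately. At
degree $d$, one can always improve the ratio of the random assignment by
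$\Omega(1/d)$~\cite{Has00}. For a resistant predicate, random sparsification
limits the improvement to $O(1/\sqrt d)$~\cite{Tre01}.

What is the true dependence on $d$? The same question for semidefinite rounding
of Boolean 2-CSPs has recently seen rapid progress~\cite{GHL26,BGH26,Gho26}. For
resistant predicates, the natural guess has been $1/\sqrt d$, which is correct
for parity constraints of odd arity~\cite{BMO15}. We determine the answer for
satisfiability up to logarithmic factors, and find a different exponent.

\begin{theorem}[Max-E$k$SAT]\label{thm:sat}
Fix $k\ge4$. There is a constant $C$ such that the following hold for all
sufficiently large $d$.
\begin{enumerate}
\item[\textup{(i)}] A randomized polynomial-time algorithm has expected
approximation ratio at least $1-2^{-k}+d^{-2/3}(\log d)^{-C}$ on weighted
Max-E$k$SAT instances of degree at most $d$.
\item[\textup{(ii)}] Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no such
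algorithm has ratio $1-2^{-k}+d^{-2/3}(\log d)^{17}$, even on unweighted
instances.
\end{enumerate}
\end{theorem}

The algorithm makes no use of the form of the constraints.

\begin{theorem}[Gain for every CSP]\label{thm:alg}
Fix an arity $k$, a finite alphabet, and $\delta>0$. There are a constant $C$
and a randomized polynomial-time algorithm with the following guarantee for all
sufficiently large $d$. On a weighted instance of degree at most $d$, it returns
an assignment $x$ with $\val(x)\ge\mu$. If $\opt\ge\mu+\delta$, then
\[
 \E[\val(x)]\ge\mu+d^{-2/3}(\log d)^{-C}.
\]
\end{theorem}

The polynomial bounding the running time does not depend on $d$. Some hypothesis
on $\opt$ is necessary, since Max-Cut on a clique has $\opt=\mu+O(1/d)$. The
hypothesis disappears when we pass to approximation ratios.

\begin{corollary}\label{cor:ratio}
Fix an arity, an alphabet, and $0<\mu_0<1$. On weighted instances of degree at
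most $d$ with $\mu\ge\mu_0$, a randomized polynomial-time algorithm has expected
approximation ratio $\mu_0+\tOm(d^{-2/3})$.
\end{corollary}

In particular, every approximation-resistant predicate admits a gain of
$\tOm(d^{-2/3})$ over its optimal worst-case ratio. The next theorem shows that
no smaller exponent holds for all of them.

\begin{theorem}[Hardness for disjunctions]\label{thm:hard}
Fix $k\ge4$ and a sufficiently large $d$. For unweighted Max-E$k$SAT instances
of degree at most $d$, it is NP-hard under randomized reductions to distinguish
\[
 \opt\ge1-O(1/d)\qquad\text{from}\qquad
 \opt\le1-2^{-k}+O\bigl(d^{-2/3}(\log d)^{16}\bigr).
\]
The implicit constants depend only on $k$.
\end{theorem}

The restriction $k\ge4$ is necessary. At arity three, our algorithm gains
$\tOm(d^{-1/2})$ (Proposition~\ref{prop:three}), which matches~\cite{Tre01} up
to logarithms. We do not determine the powers of $\log d$, or which individual
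predicates of larger arity allow an exponent below $2/3$.

\subsection{Prior Work and Comparison of Guarantees}

H{\aa}stad~\cite{Has00} obtained the gain $\Omega(1/d)$ for general Boolean
CSPs. For Max-3XOR, Farhi, Goldstone, and Gutmann~\cite{FGG14} gave a quantum
algorithm whose first analysis gained $\Omega(d^{-3/4})$. Barak et
al.~\cite{BMO15} then obtained $\Omega(d^{-1/2})$ classically, both for
Max-$k$XOR with $k$ odd and for triangle-free instances of arbitrary Boolean
CSPs. A manuscript of H{\aa}stad~\cite{Has15} also treats the odd case. We were
unable to consult it. As we recall, it contains a bound with exponent $3/4$ for
more general constraints as well. Nothing below depends on that manuscript.

For Max-Cut, Buhai et al.~\cite{BGH26} showed that the optimal gain over the
Goemans--Williamson ratio is $\tTh(1/d)$, assuming the hardness of Unique Games.
This was the first CSP for which Trevisan's bound was shown not to be tight.
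They contrast it with approximation-resistant CSPs, for which they describe
$1/\sqrt d$ as the attainable gain. Theorem~\ref{thm:hard} shows that this
description already fails for Max-E4SAT. For Max 2-SAT, Ghoshal et
al.~\cite{GHL26} gained $\tOm(1/d^2)$ over the optimal threshold rounding, and
Ghosh~\cite{Gho26} improved the gain to $\Omega(1/d)$. Table~\ref{tab} lists the
bounds for longer clauses.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}lcc@{}}
\hline
Setting & Cited work & This paper\\ \hline
General CSPs with $\opt\ge\mu+\delta$, algorithm
 & $\Omega(d^{-1})$~\cite{Has00} & $\tOm(d^{-2/3})$\\
Max-E$k$SAT with $k\ge4$, algorithm
 & $\Omega(d^{-1})$~\cite{Has00} & $\tOm(d^{-2/3})$\\
Max-E$k$SAT with $k\ge4$, hardness
 & $O(d^{-1/2})$~\cite{Tre01} & $\tO(d^{-2/3})$\\ \hline
\end{tabular}
\caption{Gains over the random assignment at degree $d$. The first row concerns
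the value and the others concern the ratio. See the text for~\cite{Has15}.}
\label{tab}
\end{table}

\subsection{Proof Overview}

\paragraph{Where the exponent comes from.}
Expand $\val-\mu$ as a multilinear polynomial. Label some variables at random,
and bias each remaining variable toward the sum of the votes that it receives
from its monomials. Biases of size $p$ gain about $p/\sqrt d$. A monomial with
$j\ge2$ biased variables can lose $p^j$ times its weight. We cancel the terms
with $j=2$ by adding Gaussian noise with the opposite correlations, and the
terms with $j=3$ by a random rescaling. What remains is $p/\sqrt d-p^4$. Its
maximum has order $d^{-2/3}$ and is attained at $p$ of order $d^{-1/6}$.

\paragraph{When can the pair terms be cancelled?}
The noise needs a positive semidefinite covariance. This requires a spectral
bound on the votes, which may fail. Call a set of variables \emph{heavy} if it
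lies in more than $d^{2/3}$ monomials, and join two variables of a monomial when
they form a heavy pair. If this graph is connected, a counting argument gives
the spectral bound. The same is true if it has two components and one of them is
not heavy. If it has at least three components, we restrict to a cubic form and
use its large singular values to obtain a larger gain, which pays for the
cancellation. The remaining monomials are products of two heavy sets. Each
variable is in only $O(d^{1/3})$ heavy sets, so we can bias the parity of each
one by about $d^{-1/3}$ in a direction chosen by a semidefinite program. This
again gains $d^{-2/3}$.

\paragraph{Why the quartic loss is real.}
Start with a hard system of three-variable parity equations of degree about $u$,
and replace each variable by a cloud of $u$ copies. The degree becomes
$d\approx u^3$. If the cloud averages have size $p$, the equations contribute
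about $p^3/\sqrt u$. We add quartic terms that charge $p^4$. They are arranged
in cliques of size about $u^2$, so they offer a gain of only $O(u^{-2})$
themselves. The total $p^3/\sqrt u-p^4$ is also $O(u^{-2})$, that is,
$O(d^{-2/3})$. Both kinds of terms come from clauses that the intended
assignment satisfies, and the unwanted quadratic terms of these clauses cancel.

\subsection{Comparison of Proof Techniques}

The local updates in~\cite{BGH26,Gho26} balance a linear gain against a
quadratic cost of interference. Here the quadratic cost is removed, and the
quartic cost sets the step size. Splitting the variables into a random part and
a responding part is the method of~\cite{BMO15}, which builds on~\cite{KN08}.
The same work rescales biases to separate the degrees of a polynomial. Our
clipped Gaussian rounding is that of Charikar and Wirth~\cite{CW04}, and fixing
the parities of disjoint sets is in the spirit of~\cite{Has00}. The matrix
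moment bound in Lemma~\ref{lem:one} is a form of the noncommutative Khintchine
inequality~\cite{HP93,Buc01}, which we prove in the version needed.

The reduction begins with Trevisan's sampling~\cite{Tre01}. As in~\cite{BGH26},
assignments that pay a large penalty are allowed a large sampling error. Our
treatment of sparse vectors follows the Kahn--Szemer\'edi
argument~\cite{FKS89}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} restates the algorithmic task as one of prescribing
moments. Section~\ref{sec:votes} constructs two samplers, and
Section~\ref{sec:general} uses them to prove Theorem~\ref{thm:alg}.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard} and can be read on its own.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Instances and Notation}

Boolean labels are $\pm1$, and $x^S=\prod_{i\in S}x_i$. Throughout, $k$ and
$\delta$ are fixed and $d$ is sufficiently large. The symbols $\tO$, $\tOm$, and
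$\tTh$ hide fixed powers of $\log d$. The power in a conclusion may depend on
the powers in the hypotheses, but never on the number $n$ of variables. We write
$\|\cdot\|$ for the operator norm of a matrix and $\|\cdot\|_t$ for the $L_t$
norm of a random variable. Put
\[
 \lambda=d^{-2/3},\qquad p=d^{-1/6},\qquad q=\lceil5\log_2d\rceil .
\]
We will use the identities
\begin{equation}\label{eq:identities}
 \lambda^2d=p^2,\qquad p^4=\lambda,\qquad p^2d=1/\lambda,\qquad
 d^2\lambda=1/\lambda^2 .
\end{equation}

A polynomial $f$ of degree at most $k$ in independent standard Gaussians, or in
independent uniform signs, satisfies the hypercontractive inequality
$\|f\|_t\le t^{k/2}\|f\|_2$ for $t\ge2$~\cite{OD14}. Wick's formula says that
the expectation of a product of centered jointly Gaussian variables is the sum,
over pairings of the factors, of the products of the paired covariances. We
describe algorithms in real arithmetic, with Gaussian draws and symmetric
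eigendecompositions as polynomial-time primitives.

\subsection{Prescribing Moments}

An \emph{array} $B$ has a real entry $B_S$ for each $S\subseteq[n]$ with
$1\le|S|\le k$.

\begin{definition}[Realizability]\label{def:real}
An array $B$ is \emph{$(\theta,\eta)$-realizable} if we can sample, in
polynomial time, a vector $x\in\{\pm1\}^n$ with
\[
 \bigl|\E[x^S]-\theta\lambda B_S\bigr|\le\theta\lambda\eta
 \qquad\text{for all }1\le|S|\le k .
\]
\end{definition}

The definition also controls the sets on which $B$ vanishes, so it accounts for
all interference. Three closure properties follow by mixing samplers. We may
decrease $\theta$ by mixing with the uniform distribution. A sum of $N$ arrays,
each $(\theta,\eta)$-realizable, is $(\theta/N,N\eta)$-realizable. Finally, if
every outcome of an efficiently sampled random array is
$(\theta,\eta)$-realizable, then so is its expectation.

It is enough to construct real vectors with the required moments.

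\begin{lemma}[Rounding]\label{lem:round}
Let $y$ be a random real vector with $\|y_i\|_q\le1/2$ for all $i$. From a
sample of $y$ we can produce a sign vector $x$ with
$|\E[x^S]-\E[y^S]|\le d^{-2}$ whenever $|S|\le k$.
\end{lemma}

\begin{proof}
Clip each $y_i$ to $[-1,1]$, and draw independent signs with these means. The
error is at most the expectation of $|y^S|$ on the event that a coordinate in
$S$ is clipped. This event has probability at most $k2^{-q}\le kd^{-5}$. Since
$q\ge2k$, H\"older's inequality gives $\|y^S\|_2\le1$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{Tensors and Their Slices}

Let $V_1,\dots,V_r$ be disjoint sets of variables, where $r\le k$. We regard a
tensor $B\in\R^{V_1\times\dots\times V_r}$ as the array with entry
$B_{s_1\dots s_r}$ at $\{s_1,\dots,s_r\}$ and zero elsewhere. For
$J\subseteq[r]$, the \emph{flattening} $B^J$ is the matrix with rows indexed by
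$\prod_{\ell\in J}V_\ell$ and columns indexed by $\prod_{\ell\notin J}V_\ell$.
Its rows are the \emph{$J$-slices} of $B$. Let $\rho_J(B)$ be the largest
squared Euclidean norm of a $J$-slice. Enlarging $J$ cannot increase
$\rho_J(B)$.

\section{Gain from Compensated Votes}\label{sec:votes}

In this section $1\le K=\tO(1)$ and $\tOm(1)=\eta\le1$. Each resulting $\theta$
depends only on $k,d,K,\eta$.

\subsection{Updating One Part}

\begin{lemma}[One responding part]\label{lem:one}
Let $B\in\R^{V_1\times\dots\times V_r}$ satisfy $\rho_{\{1\}}(B)\le Kd$. Suppose
that every $J\subseteq[r]$ containing $1$ satisfies
\[
 \rho_J(B)\le K/\lambda\qquad\text{or}\qquad\|B^J\|\le K/\lambda .
\]
Then $B$ is $(\theta,\eta)$-realizable for some $\theta=\tOm(1)$.
\end{lemma}

\begin{proof}
Draw independent standard Gaussians $\xi_a$ for all $a\notin V_1$. The vote at
$i\in V_1$ is
\[
 m_i=\lambda\sum_{s_2,\dots,s_r}B_{is_2\dots s_r}\,\xi_{s_2}\cdots\xi_{s_r}.
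\]
We have $\|m_i\|_2^2\le\lambda^2Kd=Kp^2$, and hence $\|m_i\|_q=\tO(p)$. All sets
$J,J'$ below contain $1$. Let $\mathcal H$ consist of those $J$ with
$\rho_J(B)>K/\lambda$. If $J'\subseteq J\in\mathcal H$, then $J'\in\mathcal H$,
so $\|B^{J'}\|\le K/\lambda$.

\emph{Isolate the harmful correlations.}
Let $\Sigma_J$ be the conditional expectation of $mm^{\top}$ given the Gaussians
in the parts $V_\ell$ with $\ell\in J\setminus\{1\}$. Put
\begin{equation}\label{eq:sigma}
 \Sigma=\sum_{J\in\mathcal H}\ \sum_{J'\subseteq J}
        (-1)^{|J\setminus J'|}\,\Sigma_{J'} .
\end{equation}
We claim that for $i,j\in V_1$ and every set $W$ disjoint from $V_1$,
\begin{equation}\label{eq:pairs}
 \bigl|\E[\xi^W(m_im_j-\Sigma_{ij})]\bigr|\le2^kK\lambda .
\end{equation}
Write $e=\E[\xi^Wm_im_j]$. The quantity $\E[\xi^W(\Sigma_{J'})_{ij}]$ equals $e$
if $W\subseteq\bigcup_{\ell\in J'}V_\ell$, and zero otherwise. So we may assume
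$e\ne0$. The product $m_im_j$ is homogeneous of degree two in each part
$V_2,\dots,V_r$. Hence, for some $J$, the set $W$ consists of exactly two
variables from each $V_\ell$ with $\ell\in J\setminus\{1\}$. By
inclusion--exclusion, $\E[\xi^W\Sigma_{ij}]$ is $e$ if $J\in\mathcal H$ and zero
otherwise. In the first case the left side of \eqref{eq:pairs} vanishes. In the
second, $e$ is $\lambda^2$ times a sum of $2^{|J|-1}$ inner products of
$J$-slices, each at most $K/\lambda$ in absolute value. This proves
\eqref{eq:pairs}.

\emph{Bound their spectrum.}
Fix $J\in\mathcal H$. Contract $B$ with the Gaussians in the parts
$J\setminus\{1\}$, obtaining a matrix $X$ with rows in $V_1$ and columns in
$\prod_{\ell\notin J}V_\ell$. Then $\Sigma_J=\lambda^2XX^{\top}$. By Wick's
formula, $\E[(XX^{\top})^q]$ is a sum of at most $(2q)^{qk}$ terms. Each term is
specified by one pairing of the $2q$ factors for each
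$\ell\in J\setminus\{1\}$. Paired factors share their index in $V_\ell$, and
that index is summed.

Read such a term from right to left. Keep a tensor factor $\R^{V_\ell}$ for each
pair that has been opened and not yet closed. Each copy of $B$ maps its incoming
matrix index and the indices it closes to its outgoing matrix index and the
indices it opens. It acts as the identity on the other tensor factors. Part $1$
and the parts outside $J$ are on opposite sides of this map. The map is
therefore $B^{J'}$ or its transpose for some $J'\subseteq J$, and has norm at
most $K/\lambda$. Multiplying these norms gives
\[
 \bigl\|\E[\Sigma_J^{\,q}]\bigr\|\le(R_0/2)^q,\qquad R_0=2K^2(2q)^k .
\]

Obtain $\widetilde\Sigma_J$ from $\Sigma_J$ by lowering every eigenvalue above
$R_0$ to $R_0$. Since
$(\Sigma_J-\widetilde\Sigma_J)^2\preceq R_0^{2-q}\Sigma_J^{\,q}$, each entry of
$\Sigma_J-\widetilde\Sigma_J$ has second moment at most $R_0^22^{-q}$. Define
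$\widetilde\Sigma$ by \eqref{eq:sigma} with these truncated matrices. Then
$\|\widetilde\Sigma\|\le R:=4^kR_0$ always, and \eqref{eq:pairs} holds for
$\widetilde\Sigma$ with right side $\tO(\lambda)$. Moreover,
$0\preceq\widetilde\Sigma_J\preceq\Sigma_J$ implies
$|(\widetilde\Sigma_J)_{ij}|^2\le(\Sigma_J)_{ii}(\Sigma_J)_{jj}$. By Jensen's
inequality, $\|\widetilde\Sigma_{ij}\|_{q/2}=\tO(p^2)$.

\emph{Add the compensating noise.}
Given $\xi$, draw a centered Gaussian $g\in\R^{V_1}$ with covariance
$RI-\widetilde\Sigma$. Independently, let $t=\tau$ with probability $8/9$ and
$t=-2\tau$ otherwise. Thus $\E[t]=2\tau/3$ and $\E[t^3]=0$. With
$\varepsilon=1/(2\sqrt q)$, set
\[
 y_i=t(m_i+g_i)\quad(i\in V_1),\qquad y_a=\varepsilon\xi_a\quad(a\notin V_1).
\]
Lemma~\ref{lem:round} applies when $\tau$ is a sufficiently small inverse power
of $\log d$.

Consider $1\le|S|\le k$, and let $j=|S\cap V_1|$. If $j=0$ or $j=3$, then
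$\E[y^S]=0$. If $j=1$, then $\E[y^S]=\theta\lambda B_S$, where
$\theta=2\tau\varepsilon^{r-1}/3$. If $j=2$, then \eqref{eq:pairs} for
$\widetilde\Sigma$ gives $|\E[y^S]|\le\tau^2\tO(\lambda)$. If $j\ge4$, apply
Wick's formula to $g$ conditionally on $\xi$. The variables in $S$ are distinct,
so only off-diagonal covariances occur. Each variable of $S\cap V_1$ contributes
a factor $m_i$, or shares a factor $-\widetilde\Sigma_{ii'}$ with one other
variable. H\"older's inequality gives
$|\E[y^S]|\le\tau^4\tO(p^4)=\tau^4\tO(\lambda)$.

The hidden factors do not depend on $\tau$. After rounding, every error is at
most $\tau^2\tO(\lambda)+d^{-2}$. This is at most $\theta\lambda\eta$ for a
suitable $\tau=\tOm(1)$.
\end{proof}

\subsection{Updating Three Parts}

For three parts, we can dispense with the spectral bound $K/\lambda$. The weak
bound in the next lemma serves only to limit the number of scales.

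\begin{lemma}[Three responding parts]\label{lem:three}
Let $A\in\R^{V_1\times V_2\times V_3}$. Suppose that $\rho_J(A)\le Kd$ and
$\|A^J\|\le Kd$ when $|J|=1$, and that $\rho_J(A)\le K/\lambda$ when $|J|=2$.
Then $A$ is $(\theta,\eta)$-realizable for some $\theta=\tOm(1)$.
\end{lemma}

\begin{proof}
\emph{Separate the scales.}
Put $M_\ell=\lambda^2A^{\{\ell\}}(A^{\{\ell\}})^{\top}$. Its diagonal entries
are at most $Kp^2$. For $v=1,2,4,\dots$, let $\Pi_{\ell,v}$ be its spectral
projection for the interval $[v,2v)$. Only $O(\log d)$ of these are nonzero. Let
$H_\ell=\sum_v\Pi_{\ell,v}$. Since $v\Pi_{\ell,v}\preceq M_\ell$ and
$H_\ell\preceq M_\ell$,
\begin{equation}\label{eq:diag}
 v(\Pi_{\ell,v})_{ii}\le Kp^2,\qquad(H_\ell)_{ii}\le Kp^2 .
\end{equation}
A matrix with subscript $\ell$ will act on the $\ell$th index of a tensor. Let
$B=Q_1Q_2Q_3A$, where each $Q_\ell$ is a spectral projection of $M_\ell$,
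possibly the identity. Then $B^{\{1\}}=Q_1A^{\{1\}}(Q_2\otimes Q_3)$, and
similarly for the other parts. It follows that
\begin{equation}\label{eq:filter}
 \lambda^2B^{\{\ell\}}(B^{\{\ell\}})^{\top}\preceq Q_\ell M_\ell\preceq M_\ell,
 \qquad\rho_{\{\ell\}}(B)\le Kd .
\end{equation}
Decompose
\begin{equation}\label{eq:decomp}
\begin{split}
 A={}&(I-H_1)A+H_1(I-H_2)A+H_1H_2(I-H_3)A\\
    &+\sum_{v_1,v_2,v_3}\Pi_{1,v_1}\Pi_{2,v_2}\Pi_{3,v_3}A .
\end{split}
\end{equation}
There are $O(\log^3d)$ terms. After dividing $\eta$ by their number, it suffices
to realize each one.

\emph{Terms with a small singular value.}
First let $B=Q_1Q_2Q_3A$ with each $Q_\ell\in\{I,H_\ell\}$. We show that
$\rho_J(B)\le K^2/\lambda$ when $|J|=2$. By symmetry, take $J=\{1,2\}$. The
projection $Q_3$ cannot lengthen a $J$-slice, so we may omit it. If $Q_1=Q_2=I$,
use the hypothesis. Otherwise we may assume $Q_1=H_1$. Row $i$ of $H_1$ has
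squared norm $(H_1)_{ii}$. Cauchy--Schwarz, \eqref{eq:diag}, and
\eqref{eq:filter} give
\[
 \sum_l(H_1Q_2A)_{ijl}^2\le(H_1)_{ii}\,\rho_{\{2\}}(Q_2A)\le K^2p^2d=K^2/\lambda .
\]
Each of the first three terms of \eqref{eq:decomp} is a difference of two such
tensors, so it has $\rho_J\le4K^2/\lambda$ whenever $|J|\ge2$. By
\eqref{eq:filter}, the $\{\ell\}$-flattening of the $\ell$th term has norm at
most $1/\lambda$. Lemma~\ref{lem:one} applies with $V_\ell$ as the responding
part.

\emph{Terms with three large singular values.}
Let $B=\Pi_{1,v_1}\Pi_{2,v_2}\Pi_{3,v_3}A$, and relabel the parts so that
$v=v_1$ is the smallest scale. Draw independent centered Gaussians $h_2,h_3$
with covariances $v\Pi_{2,v_2}$ and $v\Pi_{3,v_3}$. Define
\[
 h_{1,i}=\frac{\lambda}{v}\sum_{j,l}B_{ijl}\,h_{2,j}h_{3,l},\qquad
 h=(h_1,h_2,h_3).
\]
The projections fix $B$, so
\[
 \E[h_{1,i}h_{2,j}h_{3,l}]=v\lambda B_{ijl},\qquad
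 \E[h_1h_1^{\top}]=\lambda^2B^{\{1\}}(B^{\{1\}})^{\top}.
\]
Negating any two parts preserves the law of $h$. Hence $h$ has mean zero, its
covariance $\Gamma$ is block diagonal, and its other third moments vanish. By
\eqref{eq:diag} and \eqref{eq:filter}, $\|\Gamma\|\le2v$ and
$\Gamma_{ii}\le Kp^2$. Each coordinate of $h$ therefore has $L_q$ norm $\tO(p)$.

Let $h'$ be a centered Gaussian with covariance $I-\Gamma/(2v)$. Set $y=\tau h$
with probability $1/(1+2v)$, and $y=\tau h'$ otherwise. Put $y=0$ outside the
three parts. The off-diagonal second moments cancel exactly. Thus, for
$1\le|S|\le3$,
\[
 \E[y^S]=\theta\lambda B_S,\qquad\theta=\frac{\tau^3v}{1+2v}\ge\frac{\tau^3}3 .
\]
For $|S|\ge4$, H\"older's inequality for $h$ and Wick's formula for $h'$ give
$|\E[y^S]|\le\tau^4\tO(p^4)=\tau^4\tO(\lambda)$. Choose a sufficiently small
$\tau=\tOm(1)$, apply Lemma~\ref{lem:round}, and decrease $\theta$ to
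$\tau^3/3$.
\end{proof}

\section{The Gain for General CSPs}\label{sec:general}

\subsection{Heavy Sets and Split Monomials}

Let $\mathcal F$ be a family of nonempty sets of size at most $k$, with each
variable in at most $d$ sets. For a nonempty set $U$, let $\deg(U)$ be the
number of members of $\mathcal F$ containing $U$. Call $U$ \emph{heavy} if
$\deg(U)>1/\lambda$, and \emph{light} otherwise. For every variable $i$,
\begin{equation}\label{eq:count}
 \sum_{U\ni i}\deg(U)\le2^kd .
\end{equation}
In particular, $i$ lies in at most $2^kd\lambda$ heavy sets.

For $S\in\mathcal F$, let $G_S$ be the graph on $S$ whose edges are the heavy
pairs. Call $S$ \emph{split} if $G_S$ has exactly two components and both are
heavy sets. On all other sets we can prescribe arbitrary moments of order
$\lambda$, up to logarithms.

\begin{lemma}[Main lemma]\label{lem:main}
Let $B$ be an array with entries in $[-1,1]$, supported on the members of
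$\mathcal F$ that are not split. For every $\eta=\tOm(1)$, it is
$(\theta,\eta)$-realizable for some $\theta=\tOm(1)$.
\end{lemma}

\begin{proof}
\emph{Reduce to a tensor.}
Order each set $S$ in the support as $(s_1,\dots,s_r)$. If $G_S$ has at least
three components, take $s_1,s_2,s_3$ from different components. If it has
exactly two, take $s_1$ from a light component. Write
$s_J=\{s_\ell:\ell\in J\}$. Classify the sets by $r$ and, for every nonempty
$J\subseteq[r]$, by $\lceil\log_2\deg(s_J)\rceil$ and by whether $s_J$ is heavy.
There are $\tO(1)$ classes, so we may treat one class at a time.

Place each variable independently and uniformly in one of $V_1,\dots,V_r$. Keep
the entries with $s_\ell\in V_\ell$ for all $\ell$. The expectation of the
resulting array is $r^{-r}$ times the array of the class. It therefore suffices
to realize each outcome, which we again call $B$. This tensor has
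$\rho_J(B)\le d$ for every nonempty $J$, and $\rho_J(B)\le1/\lambda$ when $s_J$
is light.

\emph{At most two components.}
We check the hypothesis of Lemma~\ref{lem:one} for each $J\ni1$. The slice bound
holds if $s_J$ is light or $J=[r]$. Otherwise there is a heavy pair
$\{s_a,s_b\}$ with $a\in J$ and $b\notin J$. Indeed, without one, $s_J$ would be
a proper union of components containing $s_1$, and so would be the chosen light
component. The positions $a,b$ can be fixed for the whole class.

Let $D$ be the power of two with $D/2<\deg(s_J)\le D$ throughout the class. Each
row of $B^J$ has at most $D$ nonzero entries. A column determines $s_b$. By
\eqref{eq:count}, there are then at most $2^kd\lambda$ choices of $s_a$, and for
each of them at most $2^{k+1}d/D$ choices of $s_J$. The squared norm of a matrix
is at most its largest absolute row sum times its largest absolute column sum.
Hence
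\[
 \|B^J\|^2\le D\cdot2^kd\lambda\cdot\frac{2^{k+1}d}{D}
 =\frac{2^{2k+1}}{\lambda^2},
\]
and Lemma~\ref{lem:one} applies.

\emph{At least three components.}
Assign uniform signs $\xi$ to the variables outside $V=V_1\cup V_2\cup V_3$.
Contract $B$ with these signs to obtain $A\in\R^{V_1\times V_2\times V_3}$. For
$J\subseteq\{1,2,3\}$, the squared norm of a $J$-slice of $A$ has mean at most
$\rho_J(B)$. By hypercontractivity for each entry and the triangle inequality,
its $L_q$ norm is at most $(2q)^k\rho_J(B)$.

Put $K=2(2q)^k$. Call a slice bad if $|J|=1$ and its squared norm exceeds $Kd$,
or if $|J|=2$ and its squared norm exceeds $K/\lambda$. The pairs among
$s_1,s_2,s_3$ are light, so each slice is bad with probability at most $2^{-q}$.
Obtain $A'$ by setting all entries of bad slices to zero. An entry lies in six
of these slices, and so
\[
 \E|A_{ijl}-A'_{ijl}|\le\sqrt d\cdot\sqrt{6\cdot2^{-q}}\le1/d .
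\]
Each column of $(A')^{\{\ell\}}$ has at most $d$ nonzero entries.
Cauchy--Schwarz gives $\|(A')^{\{\ell\}}\|^2\le d\cdot Kd$. Thus
Lemma~\ref{lem:three} realizes $A'$ on $V$ with error $\eta/2$, and with a
$\theta$ that does not depend on $\xi$. Use the labels $\xi$ outside $V$.

If $S$ is nonempty and misses $V$, then $\E[x^S]=0=B_S$. Otherwise $\E[x^S]$ is
within $\theta\lambda\eta/2$ of
$\theta\lambda\E[\xi^{S\setminus V}A'_{S\cap V}]$. Since
$\E[\xi^{S\setminus V}A_{S\cap V}]=B_S$ and $1/d\le\eta/2$, this realizes $B$.
\end{proof}

\subsection{Products of Two Heavy Sets}

Give each heavy set $U$ a sign $z_U$, and define an array by
\[
 Z_S(z)=\sum_{\{U,U'\}}z_Uz_{U'},
\]
where the sum is over the partitions of $S$ into two heavy sets. A heavy subset
of $S$ is a clique in $G_S$. A split set therefore has exactly one such
partition, namely the partition into components.

\begin{lemma}\label{lem:split}
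For every $z$ and $0<\tau\le1$, the array $Z(z)$ is
$(\tau^2,O(\tau))$-realizable.
\end{lemma}

\begin{proof}
Mark each heavy set independently with probability $\tau\sqrt\lambda$. Select
the marked sets that meet no other marked set. Draw a uniform sign $\zeta$, and
choose $x$ uniformly subject to $x^U=\zeta z_U$ for every selected $U$.
Conditionally, $x^S$ has mean zero unless $S$ is a union of selected sets.
Averaging over $\zeta$ removes unions of an odd number of sets. Unions of four
or more contribute $O(\tau^4\lambda^2)$.

A heavy set meets at most $k2^kd\lambda=k2^k/\sqrt\lambda$ others. Two given
disjoint heavy sets are therefore both selected with probability
$\tau^2\lambda(1-O(\tau))$. Summing over the partitions of $S$ gives
$\E[x^S]=\tau^2\lambda(Z_S(z)+O(\tau))$.
\end{proof}

\subsection{From Moments to an Approximation Ratio}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
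The method of conditional expectations finds an assignment of value at least
$\mu$. We return the better of that assignment and the one constructed below.

\emph{Boolean variables.}
Write $P(x)=2^{-k}(\val(x)-\mu)=\sum_{S\in\mathcal F}c_Sx^S$, where
$\mathcal F$ is the family of sets with nonzero coefficients. Then
$\sum_S|c_S|\le1$, and each variable lies in at most $2^kd$ sets. After changing
$d$ and $\delta$ by constant factors, we may assume that $\mathcal F$ has degree
at most $d$ and that $P(x^*)\ge\delta$ for some $x^*$. A sampler that
$(\theta,\eta)$-realizes $B$ satisfies
\begin{equation}\label{eq:gain}
 \E[P(x)]\ge\theta\lambda\Bigl(\sum_Sc_SB_S-\eta\Bigr).
\end{equation}

Let $w$ be the sum of $|c_S|$ over the sets that are not split. If
$w\ge2^{-k-1}\delta$, apply Lemma~\ref{lem:main} with $B_S=\sgn(c_S)$ on these
sets and $\eta=2^{-k-2}\delta$. Then \eqref{eq:gain} gives
$\E[P(x)]=\tOm(\lambda)$.

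Otherwise consider the multilinear quadratic form $Q(z)=\sum_Sc_SZ_S(z)$. At
$z_U=(x^*)^U$, the entry $Z_S(z)$ is $(x^*)^S$ times an integer between $0$ and
$2^k$. That integer is one when $S$ is split. Hence
$\max Q\ge\delta-2^kw\ge\delta/2$. By solving the standard semidefinite
relaxation, we find the covariance of a centered Gaussian vector $g$ with unit
variances and $\E[Q(g)]\ge\delta/3$. Lemma~\ref{lem:round}, applied to
$g/(2\sqrt q)$, gives signs $z$ with
\[
 \E[Q(z)]\ge\frac{\delta}{12q}-2^kd^{-2}\ge\frac{\delta}{13q}.
\]
Apply Lemma~\ref{lem:split} to $z$, with $\tau$ a sufficiently small multiple of
$\delta/q$. Averaging \eqref{eq:gain} over $z$ gives $\E[P(x)]=\tOm(\lambda)$.

\emph{Larger alphabets.}
For an alphabet $\mathcal A$, choose a constant $b$ with
$k(1-1/|\mathcal A|)^{2^b}\le\delta/2$. Replace each variable by $b$ bits,
decoded through its own uniformly random table $\{\pm1\}^b\to\mathcal A$. This
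gives a Boolean instance of arity $kb$ and degree at most $d$. Let $\mu'$ and
$\opt'$ be its mean and optimum. Then $\E[\mu']=\mu$. A given label is absent
from a table with probability $(1-1/|\mathcal A|)^{2^b}$, so
$\E[\opt']\ge\opt-\delta/2$. Thus $\opt'-\mu'\in[0,1]$ has mean at least
$\delta/2$, and is at least $\delta/4$ with probability at least $\delta/4$. The
Boolean algorithm always attains $\mu'$, and on this event it gains
$\tOm(\lambda)$ in expectation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio} and Theorem~\ref{thm:sat}(i)]
Take $\delta=(1-\mu_0)/2$. If $\opt<\mu+\delta$, the ratio is at least
$\mu/(\mu+\delta)\ge\mu_0/(\mu_0+\delta)$, a constant larger than $\mu_0$.
Otherwise use Theorem~\ref{thm:alg} and $\opt\le1$. For Max-E$k$SAT, take
$\mu_0=1-2^{-k}$.
\end{proof}

\subsection{Arity Three}

For comparison, we record what happens when there are no quartic terms.

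\begin{proposition}\label{prop:three}
For Boolean CSPs of arity three, Theorem~\ref{thm:alg} holds with $d^{-1/2}$ in
place of $d^{-2/3}$.
\end{proposition}

\begin{proof}
Use $\lambda=d^{-1/2}$ and $p=1$, so that $\lambda^2d=p^2$ still holds. In the
proof of Lemma~\ref{lem:one}, take $\mathcal H=\{\{1\}\}$. We now need
\eqref{eq:pairs} only for $|W|\le1$, where its left side is zero, and the case
$j\ge4$ does not occur. That lemma therefore requires only
$\rho_{\{1\}}(B)\le Kd$ and $\|B^{\{1\}}\|\le K/\lambda$. Consequently
Lemma~\ref{lem:three} holds without its hypothesis for $|J|=2$.

Define $P$ as above. If its cubic coefficients have total absolute value at
least $\delta/3$, a random partition into three parts and Lemma~\ref{lem:three}
realize their signs, and \eqref{eq:gain} applies. Otherwise the linear or the
quadratic part of $P$ has maximum at least $\delta/3$. In the linear case,
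independent labels with small constant biases gain a constant. In the quadratic
case, round the Gaussian from the semidefinite relaxation as above. Its odd
moments vanish, so the gain is $\tOm(1)$.
\end{proof}

\section{Hardness for Disjunctions}\label{sec:hard}

Let $u$ be a sufficiently large integer. We start from a system of equations
$\sigma_{v_1}\sigma_{v_2}\sigma_{v_3}=\beta$ over $\{\pm1\}$, each on three
distinct variables. Its \emph{advantage} is the maximum over $\sigma$ of the
average of $\beta\sigma_{v_1}\sigma_{v_2}\sigma_{v_3}$. For every fixed
$\varepsilon>0$, it is NP-hard to distinguish advantage at least $1-\varepsilon$
from advantage at most $\varepsilon$~\cite{Has01}. We take
$\varepsilon=u^{-3}$. Until the last step of the proof, all implicit constants
in this section are absolute.

\subsection{A Sparse System of Equations}

For a variable $v$ with $o_v\ge1$ occurrences, create a group $N_v$ of $u^6o_v$
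\emph{sites}. Let $N$ be the total number of sites. Sample $T=uN$ equations on
the sites independently, as follows. Choose a uniform original equation, order
its variables at random, and replace each by a uniform site from its group.
Write the result as $(a_1,a_2,a_3;\beta)$. Each $a_\ell$ is uniform among all
$N$ sites.

For $y\in[-1,1]^N$, let $F(y)=\E[\beta y_{a_1}y_{a_2}y_{a_3}]$, and let
$\widehat F(y)$ be the corresponding average over the sample. Define
\[
 f_v=\frac1{|N_v|}\sum_{a\in N_v}y_a^2,\qquad
 \mathcal E(y)=u^{-2}+\sum_v\frac{|N_v|}{N}f_v^2 .
\]
The clauses will charge a constant multiple of $\mathcal E(y)$, up to
$O(u^{-2})$. We first bound the sampling error by the same quantity.

\begin{lemma}[Sampling error]\label{lem:sample}
With probability at least $0.99$, every $y\in[-1,1]^N$ satisfies
\[
 |\widehat F(y)-F(y)|=O\bigl(u^{-1/2}(\log u)^4\,\mathcal E(y)^{3/4}\bigr).
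\]
\end{lemma}

\begin{proof}
\emph{Vectors with entries in $\{0,\pm1\}$.}
For such a vector $\chi$, let $\psi(\chi)$ be the larger of $u^{-2}$ and the
fraction of its entries that are nonzero. For $u^{-2}\le\psi\le1$, at most
$(2e/\psi)^{\psi N}=\exp(O(\psi N\log u))$ vectors have $\psi(\chi)\le\psi$.

Consider three such vectors, one for each position of an equation. Number the
positions so that their parameters satisfy $\psi_1\le\psi_2\le\psi_3$. Let
$\Delta$ be the absolute difference between the sample average and the mean of
$\beta\chi_1(a_1)\chi_2(a_2)\chi_3(a_3)$. Let $\pi$ be the probability that
$\chi_1(a_1)\chi_2(a_2)\ne0$, and let $\widehat\pi$ be the frequency of this
event in the sample.

Bernstein's inequality says that an average of $T$ independent copies of a
variable in $[-1,1]$ with second moment at most $\pi$ deviates from its mean by
$O(\sqrt{\pi t/T}+t/T)$, except with probability $2e^{-t}$. Use it with $t$ a
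large multiple of $\psi_3N\log u$ for triples, and of $\psi_2N\log u$ for pairs.
Put $\kappa=(\log u)/u$. A union bound gives, for all choices simultaneously,
\[
 \Delta=O\bigl(\sqrt{\pi\kappa\psi_3}+\kappa\psi_3\bigr),\qquad
 \widehat\pi=O(\pi+\kappa\psi_2).
\]
The parameter $\psi$ has at most $N+1$ values, so the failure probability is
$O(N)\exp(-N/u^2)$. This is below $0.01$ because $N\ge u^6$. If
$\pi\ge\kappa\psi_3$, use the first bound. Otherwise use
$\Delta\le\pi+\widehat\pi$ and the second. In both cases,
\begin{equation}\label{eq:dev}
 \Delta=O\bigl(\sqrt{\pi\kappa\psi_3}+\kappa\psi_2\bigr).
\end{equation}

\emph{Sum over binary digits.}
Abbreviate $\mathcal E=\mathcal E(y)$. Up to an error of $u^{-2}$ in each
coordinate, the binary expansions of the $|y_a|$ express $y$ as a sum of
$O(\log u)$ vectors $h\chi$. Here $0<h\le1$, $\chi\in\{0,\pm1\}^N$, and
$h|\chi|\le|y|$ coordinatewise. The truncation changes $F$ and $\widehat F$ by
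$O(u^{-2})$, and $u^{-2}\le u^{-1/2}\mathcal E^{3/4}$.

For any three of these vectors, ordered as above, Cauchy--Schwarz gives
\[
 h_\ell^2\psi_\ell\le\mathcal E^{1/2},\qquad
 h_1^2h_2^2\pi\le\E[y_{a_1}^2y_{a_2}^2]=\E[f_{v_1}f_{v_2}]\le\mathcal E .
\]
Here $v_1,v_2$ are the original variables of the two sites. Since
$\psi_2\le\sqrt{\psi_2\psi_3}$ and $\mathcal E\ge u^{-2}$, \eqref{eq:dev} yields
\[
 h_1h_2h_3\Delta
 =O\bigl(\sqrt\kappa\,\mathcal E^{3/4}+\kappa\,\mathcal E^{1/2}\bigr)
 =O\bigl(u^{-1/2}(\log u)\,\mathcal E^{3/4}\bigr).
\]
Summing over the $O(\log^3u)$ triples proves the lemma.
\end{proof}

The number of sampled equations at a site is binomial with mean $3u$. Delete
every equation containing a site that occurs more than $6u$ times, and let
$D_a\le6u$ be the remaining degree of $a$. By the Chernoff and Markov
inequalities, with probability at least $0.98$ we delete at most $u^{-3}T$
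equations and at most $u^{-3}N$ sites initially have degree below $2u$. On this
event, at most $3u^{-3}N$ sites lose $u$ or more equations. Thus only
$O(u^{-3}N)$ sites have $D_a<u$. We assume this event and the event of
Lemma~\ref{lem:sample} from now on.

\subsection{The Clauses}

Give each site $a$ a cloud of Boolean variables $x_{a,i}$, where
$i\in\mathbb Z_u$, and let $y_a$ be their average. For $s\in\mathbb Z_u$, put
$s^+=s$ if $s\ne0$ and $0^+=1$. A \emph{slot} $(a,i,s)$ is the pair of distinct
variables $x_{a,i},x_{a,i+s^+}$. Write $z_{a,i,s}$ for their product, and
$\bar z_a$ for the average of the $u^2$ products at $a$. With $s$ in place of
$s^+$, this average would be $y_a^2$. Hence
\begin{equation}\label{eq:slot}
 \bar z_a\ge y_a^2-2/u .
\end{equation}

We use two kinds of tests. Each reads four distinct variables and rejects four
of the sixteen patterns. It is encoded by four clauses, one excluding each
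rejected pattern. A test that rejects violates exactly one of its clauses.

\paragraph{Parity tests.}
Take a remaining equation with right side $\beta$, and each of the three cyclic
orders $(a,b,c)$ of its sites. For every $(i,j,l)\in\mathbb Z_u^3$, let $x,x'$
be the variables of the slot $(a,i,j-l)$, and put $z=xx'$. Reject if $x=x'$ and
$xx_{b,j}x_{c,l}=-\beta$. The indicator of rejection is
\begin{equation}\label{eq:parity}
 \tfrac14\bigl(1+z-\beta(x+x')x_{b,j}x_{c,l}\bigr).
\end{equation}
Each slot at $a$ is used in exactly $uD_a$ parity tests.

\paragraph{Pair tests.}
For each group $N_v$ and each $1\le D\le6u$, divide the sites of degree $D$ in
$N_v$ into \emph{blocks} of size $uD+1$, leaving at most $uD$ sites over. Every
group has at least $u^6$ sites, so $O(u^{-3}N)$ sites are left over in total.
For every unordered pair of distinct sites $a,a'$ in a block and every $(i,s)$,
put $z=z_{a,i,s}$ and $z'=z_{a',i,s}$. Reject if $z=z'=-1$. The indicator of
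rejection is
\begin{equation}\label{eq:pair}
 \tfrac14(1-z-z'+zz').
\end{equation}
If $a$ lies in a block, each of its slots is used in exactly $uD_a$ pair tests.
The terms $z$ in \eqref{eq:parity} and $-z$ in \eqref{eq:pair} therefore cancel
at $a$.

A variable belongs to $2u$ slots, each used in at most $12u^2$ tests. It appears
in at most $12u^3$ further parity tests as $x_{b,j}$ or $x_{c,l}$. The formula
thus has degree at most $144u^3$.

\subsection{Completeness and Soundness}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $M$ be the number of tests. Each remaining equation gives $3u^3$ parity
tests, so $M\ge u^4N$.

\emph{Completeness.}
Suppose that $\sigma$ has advantage at least $1-u^{-3}$. Give the label
$\sigma_v$ to every variable in every cloud of $N_v$. All pair tests accept, and
a parity test rejects only if its equation is violated. By Markov's inequality,
with probability at least $0.99$ only an $O(u^{-3})$ fraction of the sampled
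equations are violated. Hence $\opt\ge1-O(u^{-3})$.

\emph{Expand the value.}
Now suppose that the advantage is at most $u^{-3}$, and fix any assignment $x$.
Summing \eqref{eq:parity} and \eqref{eq:pair} gives
$\val(x)=15/16+G/(16M)$, where
\begin{equation}\label{eq:G}
 G=6u^3\sum_{(a,b,c;\beta)}\beta y_ay_by_c
   -\sum_{L}\sum_{i,s}\sum_{\{a,a'\}\subseteq L}z_{a,i,s}z_{a',i,s}+O(uN).
\end{equation}
The first sum is over the remaining equations, and $L$ ranges over the blocks.
The error term accounts for the $O(u^4)$ uncancelled terms at each leftover
site.

\emph{Bound the penalty from below.}
Let $\bar z_L$ and $f_L$ be the averages of $\bar z_a$ and $y_a^2$ over $L$. By
convexity,
\[
 \sum_{i,s}\sum_{\{a,a'\}\subseteq L}z_{a,i,s}z_{a',i,s}
 =\frac12\sum_{i,s}\Bigl(\Bigl(\sum_{a\in L}z_{a,i,s}\Bigr)^2-|L|\Bigr)
 \ge\frac{u^2}2\bigl(|L|^2\bar z_L^{\,2}-|L|\bigr).
\]
By \eqref{eq:slot}, $0\le f_L\le\bar z_L+2/u$, so
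$\bar z_L^{\,2}\ge f_L^2/2-4/u^2$. Call a block \emph{good} if its sites have
degree at least $u$. Such a block has $|L|\ge u^2$. Let $y'$ equal $y$ on the
good blocks and zero elsewhere. Each block lies within one group, so Jensen's
inequality gives
\[
 \mathcal E(y')\le u^{-2}+\frac1N\sum_{L\text{ good}}|L|f_L^2 .
\]
Discard the nonnegative squares of the other blocks. The sum over blocks in
\eqref{eq:G} is then at least $u^4N\bigl(\mathcal E(y')/4-O(u^{-2})\bigr)$.

\emph{Compare the cubic term with the penalty.}
Only $O(u^{-3}N)$ sites lie outside the good blocks, and each has degree at most
$6u$. Replacing $y$ by $y'$ and then restoring the deleted equations changes the
first sum in \eqref{eq:G} by $O(u^{-3}T)$. Also, $F(y')$ is the multilinear
objective of the original system evaluated at the group averages of $y'$, so
$F(y')\le u^{-3}$. Lemma~\ref{lem:sample} now gives
\[
 \frac{G}{u^4N}\le
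 O\bigl(u^{-1/2}(\log u)^4\bigr)\,\mathcal E(y')^{3/4}
 -\frac{\mathcal E(y')}4+O(u^{-2}).
\]
For $\alpha,e\ge0$ we have $\alpha e^{3/4}-e/4\le O(\alpha^4)$. Therefore
$\opt\le15/16+O(u^{-2}(\log u)^{16})$.

\emph{Longer clauses.}
Give each clause $k-4$ new variables of its own, and replace it by its
$2^{k-4}$ extensions with all choices of signs. For every assignment, this
multiplies the fraction of violated clauses by exactly $2^{4-k}$. The degree is
at most $144\cdot2^{k-4}u^3$. Take the largest $u$ for which this is at most
$d$, so that $u=\Theta(d^{1/3})$. The reduction runs in polynomial time and
succeeds with probability at least $0.9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}(ii)]
In the first case of Theorem~\ref{thm:hard}, an algorithm with the stated ratio
has expected value at least $1-2^{-k}+d^{-2/3}(\log d)^{17}-O(1/d)$. For large
fixed $d$, this exceeds the bound in the second case by a positive constant.
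Running the algorithm a constant number of times distinguishes the two cases
with bounded error.
\end{proof}

\end{document}
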